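# Deterministic Minimum Cut in a Constant Number of Cut-Query Rounds

Claude

*Autonomous unpublished manuscript*

**Abstract.** A cut query to a hidden graph on $n$ vertices returns the weight of the edges leaving a chosen vertex set. Kenneth-Mordoch and Krauthgamer [ESA'25] showed that a randomized algorithm can find a global minimum cut using $n^{1+\epsilon}$ such queries in constantly many rounds, provided the weights are polynomially bounded integers. They asked how few rounds suffice for deterministic algorithms.

We show that neither randomness nor a bound on the weights is needed. For every $\epsilon>0$, we give a deterministic algorithm that finds an exact minimum cut of a graph with arbitrary nonnegative real weights using $O(n^{1+\epsilon})$ cut queries in $O(\epsilon^{-5})$ rounds. The best published deterministic bound is $\tilde O(n^{3/2})$ queries, even for unweighted graphs and with unrestricted adaptivity. Our main tool is a deterministic substitute for edge sampling, which exposes the internal edges of all small sets with a light boundary at once.

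## 1 Introduction

The cut function of a graph is a standard test case for submodular minimization with a value oracle. In the *cut-query model* [RSW18], an algorithm knows the vertex set of an undirected graph $G=(V,w)$, where $|V|=n$ and $w\ge0$. It learns about the weights only by evaluating
$$\mathrm{cut}_G(S)=\sum_{u\in S,\;v\notin S}w(u,v)$$
on sets $S$ of its choice. Its task is to find a nonempty $S\subsetneq V$ attaining the minimum value $\lambda(G)$. Computation between queries is unrestricted. We count the queries, and also how sequential they are.

**Definition 1.1 (Round Complexity).** An algorithm runs in $r$ *rounds* if it submits its queries in $r$ batches, each determined by the answers to the earlier batches.

With randomness, $\tilde O(n)$ queries suffice [RSW18, MN20]. For integer weights bounded by $W$, Kenneth-Mordoch and Krauthgamer [KK25] obtained $\tilde O(rn^{1+(1+\log_nW)/r})$ queries in $4r+3$ rounds. Their algorithms rely throughout on sampling random edges.

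Deterministic algorithms are much more expensive. The first truly subquadratic one makes $\tilde O(n^{5/3})$ queries on unweighted graphs [ASW25] and takes polynomially many rounds. The query bound is now $\tilde O(n^{3/2})$, for unweighted graphs [KM26, BG26] and for real weights [Lee26]. For the easier problem of connectivity, $\tilde O(n^{1+1/r})$ deterministic queries in $O(r)$ rounds suffice [ACK21]. This contrast led [KK25] to raise the following question, and to describe even polylogarithmically many rounds as a challenge.

**Question 1.2.** Can a deterministic algorithm find a minimum cut using both few queries and few rounds?

### 1.1 Main Results

We answer Question 1.2 with a constant number of rounds and a query exponent arbitrarily close to one.

**Theorem 1.3 (Deterministic Minimum Cut with $O(1)$ Rounds).** Let $C(\log\log n/\log n)^{1/3}\le\epsilon\le1$, where $C$ is an absolute constant. A deterministic algorithm finds a minimum cut of every $n$-vertex graph with nonnegative real weights using $O(n^{1+\epsilon})$ cut queries in $O(\epsilon^{-5})$ rounds.

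The smallest admissible $\epsilon$ gives $n^{1+o(1)}$ queries in $O(\log^{5/3}n)$ rounds. For fixed $\epsilon$, the theorem derandomizes the constant-round guarantee of [KK25] and removes its dependence on $W$. The price is a worse dependence on $\epsilon$.

One pass over a stream of edge updates answers a round of queries, using one counter per query. The earlier answers determine the next queries, so nothing else has to be stored.

**Corollary 1.4 (Dynamic Streams).** For every fixed $\epsilon>0$, a deterministic algorithm finds an exact minimum cut in $O(1)$ passes over a dynamic stream with polynomially bounded integer weights, keeping $\tilde O(n^{1+\epsilon})$ bits between updates.

### 1.2 Related Work

**Algorithms in the cut-query model.** The closest work is Lee's [Lee26]. It learns a hierarchy of clusters, converts it into an explicit graph in which every minimum cut remains nearly minimum, and then packs trees as in [Kar00]. We follow the same outline. Our contribution is to build the hierarchy with almost linearly many queries in constantly many rounds. The final search over trees adapts [MN20, GMW21], with the parallel matrix search of [KK25].

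**Deterministic clustering.** Clusters that a light cut can split only very unevenly are central to [KT19, HLRW24]. Boundary-linked hierarchies were introduced in [GRST21] and applied to minimum cut in [Li21]. We use both ideas, but these algorithms read every edge. Degree-preserving sparsification of an explicitly given graph appears in [CGP+18].

**Adaptivity in submodular optimization.** Minimizing a general submodular function with polynomially many queries requires $\Omega(n/\log n)$ rounds [CGJS22]. Theorem 1.3 therefore has no analogue for all submodular functions.

## 2 Technical Overview

Against a deterministic algorithm, an adversary decides which edges are found. In a dense weighted graph, every edge found may be a decoy of negligible weight, while nearly all the weight stays inside the two sides of a light cut. We therefore do not try to obtain a representative sample. We preserve only the weighted degree of every vertex into a few prescribed sets. This turns out to expose every *small* set with a light boundary, and we then repeatedly lower the threshold for being small.

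**Notation and parameters.** Write $d(v)$ for the weighted degree, $\delta$ for the minimum degree, and $\mathrm{vol}(S)=\sum_{v\in S}d(v)$. For a set $F$ of vertex pairs, $w_F$ and $\mathrm{cut}_F$ count only pairs in $F$. Degrees and volumes always count all pairs. Fix an integer $r\ge1$ and set
$$\Gamma=\lceil n^{1/r^2}\rceil,\qquad K=\Gamma^r,\qquad \tau=K^{-15},\qquad L=1+\lceil\log_2n\rceil .$$
We assume $\Gamma\ge L^{cr}$ for a large absolute constant $c$. Then every fixed polynomial in $r$ and $L$ that occurs below is at most $\sqrt\Gamma$. Moreover, $K=O(n^{1/r})$, $n\le K^r\le n^2$ and $(10L)^{16r^2}\le K$.

All procedures are deterministic and make $O(K^{46}n)$ queries per round, so the lemmas state only the number of rounds. The parameters stay fixed when vertices are contracted. A graph on at most $n$ vertices is *bounded* if $\delta>0$ and $\mathrm{vol}(V)\le n^8\delta$.

### 2.1 Deterministic Edge Sampling

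Given $F$, call a set $M$ *$s$-small* if $\mathrm{vol}(M)\le s\delta$ and $\mathrm{cut}_F(M)\le K\delta$.

**Lemma 2.1 (Edge Sampling).** Suppose we are given a bounded graph, an explicit set $F$ of pairs, a number $s\in[K^6,n^8]$, and at most $K^3$ *test sets* for each vertex. In $O(r)$ rounds one can define weights $h\ge0$ on $F$, learn them on a set of *recovered* pairs, and learn the total $h$-weight $\ell(v)$ of the other pairs at each vertex $v$, such that:

1. $|h(v,T)-w_F(v,T)|\le d(v)/K^5$ whenever $T=V$ or $T$ is a test set of $v$.
2. For every $s$-small set $M$, the recovered $h$-weight leaving $M$ plus $\sum_{v\in M}\ell(v)$ is at most $26r\,s\delta/K^5$.

The procedure repeatedly keeps a $1/K$ fraction of the pairs and multiplies their weights by $K$. The adversary can concentrate all the internal weight of $M$ on the pairs we drop. But the degrees are preserved and the boundary of $M$ is light, so the lost weight must reappear on retained pairs inside $M$. We prove that it is confined to intervals containing fewer and fewer vertices of $M$, until it is recovered. See Appendix B.

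### 2.2 Clustering in $O(r^3)$ Rounds

Connect each vertex $v$ to an artificial root by an edge of weight $\ell(v)$, and add the recovered pairs. In this explicit graph, every $s$-small set has a boundary much lighter than $s\delta$, so an expander decomposition nearly respects it. The decomposition may still cut much of the true weight. We repair this by merging clusters over $r+1$ phases, as described in Appendix C.

**Lemma 2.2 (Small-Set Decomposition).** Given a bounded graph, an explicit $F$ and $s\in[K^6,n^8]$, one can find in $O(r^2)$ rounds a partition of $V$ such that:

1. The $F$-weight between different parts is at most $6r\,\mathrm{vol}(V)/\Gamma$.
2. For every $s$-small $M$, some union $M'$ of parts has $\mathrm{vol}(M\triangle M')\le s\delta/K$.

Suppose a light cut differs by volume at most $s\delta$ from a union of the current clusters. The difference is then $s$-small with respect to the pairs inside clusters, and Lemma 2.2 reduces it by a factor of $K$. We start from a single cluster, iterate, and finish with one cleanup step. This gives the next lemma, proved in Appendix D.

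**Lemma 2.3 (Clustering).** Given a bounded graph, one can find in $O(r^3)$ rounds a partition of $V$ such that:

1. Contracting the parts divides the total volume by at least $\sqrt\Gamma$.
2. For every $S$ with $\mathrm{cut}(S)\le K\delta$, some union $S'$ of parts satisfies
$$\mathrm{cut}(S')\le10L\cdot\mathrm{cut}(S),\qquad \mathrm{vol}(S\triangle S')\le10L\Gamma\cdot\mathrm{cut}(S).$$

### 2.3 Weighted Minimum Cut in $O(r^5)$ Rounds

We need two further lemmas, proved in Appendices E and F. A cut *2-respects* a tree if at most two tree edges cross it.

**Lemma 2.4 (Weight Reduction).** In $O(r)$ rounds one can find either a cut of value zero, or a contraction of $G$ that preserves all minimum cuts and has total volume at most $n^8\lambda(G)$. In the second case $\lambda(G)>0$.

**Lemma 2.5 (2-Respecting Cuts).** Given any tree on $V$, not necessarily a subgraph of $G$, one can find in $O(r)$ rounds a lightest cut of $G$ that 2-respects it.

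*Proof of Theorem 1.3.* Take $r=\lceil47/\epsilon\rceil$. The assumption on $\Gamma$ holds when $C$ is large. Apply Lemma 2.4, and suppose it returns a contraction $G_0$. Write $\lambda=\lambda(G)>0$.

*The hierarchy.* While $G_j$ has at least two vertices, apply Lemma 2.3 and contract the parts to obtain $G_{j+1}$. Each such $G_j$ has minimum degree at least $\lambda$, so it is bounded. Its volume lies between $2\lambda$ and $n^8\lambda/\Gamma^{j/2}$, so there are at most $16r^2$ such levels. We view their vertices as subsets of $V$. They form a laminar family.

Let $X_0=X$ be a minimum cut of $G$, and obtain $X_{j+1}$ from $X_j$ by Lemma 2.3(2). The lemma applies at every level, because $\mathrm{cut}(X_j)\le(10L)^j\lambda\le K\lambda$. The last set in the sequence is $\emptyset$ or $V$. Hence $X$ or its complement is the symmetric difference of a family $\mathcal A$ of distinct hierarchy sets, with
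$$\sum_{A\in\mathcal A}\mathrm{cut}(A)\le16r^2\cdot10L\Gamma\cdot K\lambda\le K^3\lambda,\qquad\text{and therefore }|\mathcal A|\le K^3. \tag{1}$$
By laminarity, the indicator of this symmetric difference is $\sum_{A\in\mathcal A}\sigma_A\mathbf 1_A$ for some signs $\sigma_A$. If $\mathcal L$ is the Laplacian of any graph on $V$, then the value of $X$ in that graph is
$$\sum_{A,B\in\mathcal A}\sigma_A\sigma_B\,\mathbf 1_A^{\top}\mathcal L\,\mathbf 1_B. \tag{2}$$

*An explicit graph.* For each vertex $A$ at level $j$ and each level $j'\ge j$, consider the vector $(w(A,B))_B$ indexed by the level-$j'$ vertices disjoint from $A$. In one round, estimate all these vectors by Lemma A.1 with parameter $\tau$.

The quantity $\mathbf 1_A^\top\mathcal L\mathbf 1_B$ equals $-w(A,B)$ if $B$ is disjoint from $A$, and equals the sum of the vector if $B\supseteq A$. The answers therefore determine $\mathrm{cut}(A)$ exactly, and determine $\mathbf 1_A^\top\mathcal L\mathbf 1_B$ up to $\tau\,\mathrm{cut}(A)$.

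Let $\hat G$ be any nonnegatively weighted graph on $V$ consistent with all answers so far. By (1) and (2),
$$\mathrm{cut}_{\hat G}(X)\le\lambda+2\tau K^6\lambda\le1.01\lambda .$$
The algorithm is deterministic, so it runs identically on $\hat G$. Exchanging the roles of the two graphs gives $\lambda\le1.01\lambda(\hat G)$. Thus $\mathrm{cut}_{\hat G}(X)\le1.03\lambda(\hat G)$.

*Trees.* We use two classical facts about $\hat G$:

- By the Nash-Williams–Tutte theorem, some distribution on spanning trees uses each edge $e$ with probability at most $2\hat w(e)/\lambda(\hat G)$ (see [Kar00]).
- There are $n^{O(1)}$ cuts of value at most $1.03\lambda(\hat G)$ [KS96].

A random tree crosses such a cut at least once, and at most $2.06$ times in expectation. So the cut 2-respects it with probability at least $0.47$. Consequently there are $O(\log n)$ trees such that each of these cuts 2-respects one of them. Since $\hat G$ is explicit, finding the trees takes no queries. Apply Lemma 2.5 to all of them in parallel, and return the lightest cut found. Its value is at most $\mathrm{cut}_G(X)=\lambda$.

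The hierarchy takes $O(r^2)\cdot O(r^3)$ rounds, and the other steps take $O(r)$. The number of queries is $O(r^5K^{46}n)\le O(K^{47}n)\le O(n^{1+\epsilon})$. ∎

### 2.4 Open Questions

**The optimal tradeoff.** We prove no matching lower bound, and we do not expect the exponent $5$ to be optimal. Do $O(1/\epsilon)$ rounds suffice, as they do for connectivity?

**Symmetric submodular functions.** Lemma 2.1 uses the fact that a cut is a sum over pairs. Our results do not address the question of [KK25] about general symmetric submodular functions.

## A Preliminaries

### A.1 Cut Query Primitives

For disjoint $A$ and $B$, we have $2w(A,B)=\mathrm{cut}(A)+\mathrm{cut}(B)-\mathrm{cut}(A\cup B)$. So $w_F(v,T)$ costs three queries for any explicit $F$ and $T$. A query to a contraction is a query to the original graph. For a function $m$ on vertices, we write $m(S)=\sum_{v\in S}m(v)$.

We label vertices by integers in $[0,2^{L-1})$ and give unused labels weight zero. A *dyadic interval* of level $a$ has the form $[i2^a,(i+1)2^a)$. The next lemma uses the sketch of [GM07].

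**Lemma A.1.** Let $x\ge0$ be a vector indexed by a dyadic interval $J$, with sum $W$, and let $\eta\in(0,1)$. From $O(L^4/\eta^3)$ non-adaptive subset sums one can compute:

1. the value $W$, and for each dyadic $I\subseteq J$ an estimate in $[x(I),\,x(I)+\eta W/2]$;
2. a partition of $J$ into at most $5L/\eta$ dyadic intervals, each of which is a singleton or has weight at most $\eta W$.

*Proof.* Number the intervals of each level. For each of the first $\lceil2L/\eta\rceil$ primes $p$, measure the total weight of the intervals in each residue class modulo $p$. Estimate $x(I)$ by the average weight of the classes containing $I$. Two distinct numbers are congruent modulo fewer than $L$ primes, which gives (1).

For (2), take the maximal dyadic intervals that are singletons or have estimate at most $\eta W$. The parent of each has weight more than $\eta W/2$, and each level has at most $2/\eta$ such parents. ∎

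### A.2 Decomposing an Explicit Graph

The following is a rooted form of boundary-linked expander decomposition [GRST21]. It uses no queries. Put $\alpha=1/(4L+4)$.

**Lemma A.2.** Let $H$ be a weighted graph on a set $N$ of at most $n$ nodes and a root $\rho$, and let $m_0:N\to\mathbb R_{>0}$. There is a partition of $N\cup\{\rho\}$ with the following properties, where $m(v)$ is $m_0(v)$ plus the weight of the edges at $v$ that leave its part.

1. The weight between different parts is at most $m_0(N)/2$. In particular, $m(N)\le2m_0(N)$.
2. For every $U\subseteq N$, some union $U'$ of parts not containing $\rho$ has $m(U\triangle U')\le\mathrm{cut}_H(U)/\alpha$.

*Proof.* Start with one part. Split a part into $A$ and $B$ whenever the weight $x$ between them is less than $\alpha\min\{m(A),m(B)\}$, and update $m$. In this test, a side containing $\rho$ has infinite mass.

Give the root's part height $L+1$, and every other part $P$ height $1+\log_2|P|$. Consider the sum over $v\in N$ of $m(v)$ times the height of its part. In a split, some side without $\rho$ loses at least one unit of height, which lowers the sum by more than $x/\alpha$. The newly cut edges raise it by at most $2x(L+1)=x/(2\alpha)$. The sum starts at $(L+1)m_0(N)$, so the total cut weight is at most $2\alpha(L+1)m_0(N)=m_0(N)/2$.

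For (2), let $U'$ consist of the non-root parts in which $U$ has most of the mass. No part can be split further. So within each part, the mass of $U\triangle U'$ is at most $1/\alpha$ times the weight of that part's internal edges that cross $U$. Sum over the parts. ∎

## B Deterministic Edge Sampling

This section proves Lemma 2.1. Put $\gamma=K^{-5}$, $\xi=K^{-6}$ and $t=\tau s/\gamma$. Let $q\ge0$ be the least integer with $K^q\ge t$. Then $q\le8r$, and
$$K^{q+1}\le\gamma s. \tag{3}$$
For $q=0$ this follows from $s\ge K^6$. Otherwise $K^{q+1}<K^2t=K^{-8}s$.

### B.1 The Procedure

Each pair of $F$ is *live*, *recovered* or *deleted*, and the algorithm always knows which. After $i$ steps, a live pair has $h=K^iw$. A recovered pair keeps the weight it had when it was recovered, and a deleted pair has $h=0$.

Each vertex $v$ maintains a family $\mathcal I_v$ of disjoint dyadic intervals. After $i$ steps the following invariants hold:

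- Every $u$ for which $\{u,v\}$ is live lies in an interval $I_v(u)\in\mathcal I_v$.
- The live weight from $v$ into each interval of $\mathcal I_v$ is at most $\tau d(v)$.
- $|\mathcal I_v|\le B_i$, where $B_i=(5L/\tau)(10L^2)^i\le K^{17}$.

Initially all pairs of $F$ are live. Apply Lemma A.1 with parameter $\tau$ to the weights at each $v$. For every singleton interval $\{u\}$, recover the pair $\{u,v\}$, if it is live, by querying its weight. The other intervals form $\mathcal I_v$. Then perform $q$ steps, each consisting of a sampling stage and a splitting stage.

**Sampling.** A *cell* is an unordered pair of dyadic intervals. A live pair $\{u,v\}$ belongs to the cell $\{I_v(u),I_u(v)\}$. The cells *relevant* to $v$ are the cells $\{J,I\}$ with $J\in\mathcal I_v$ and $v\in I$. There are at most $B_iL$ of them, and they contain all live pairs at $v$. Each determines its interval $J$ uniquely, because $\mathcal I_v$ is a disjoint family.

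Add to the test sets of $v$ the set $V$ and, for each level $a$, the set
$$T_{v,a}=\{u:\ \{u,v\}\text{ is live and }I_u(v)\text{ has level }a\}.$$
For each $v$, each relevant cell and each test set $T$, query the live weight from $v$ into $T$ that belongs to the cell. Now choose a set of cells to keep. Multiply the weights of their live pairs by $K$, and delete all other live pairs. We require, for every $v$:

- **(a)** The live weight from $v$ into each test set changes by at most $\xi d(v)$.
- **(b)** At most $2B_iL/K$ relevant cells are kept.

Both conditions can be checked from the answers, so it suffices to show that a valid choice exists. Keep each cell independently with probability $1/K$. A cell has weight at most $\tau d(v)$ at $v$. By (a) in earlier steps, the total weight at $v$ is at most $2d(v)$. Hoeffding's inequality bounds the probability that one test fails by
$$2\exp\big(-\xi^2/(K^2\tau)\big)=2e^{-K}.$$
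By the Chernoff bound, (b) fails for $v$ with probability at most $e^{-B_iL/(3K)}$. A union bound over the $O(nK^3)$ events leaves positive probability. The algorithm takes the first valid choice.

**Splitting.** An interval $J\in\mathcal I_v$ *survives* if one of its relevant cells was kept. Apply Lemma A.1 with parameter $1/K$ to the live weights from $v$ into each surviving $J$. Recover the live pairs given by singleton intervals, and let the other intervals form the new $\mathcal I_v$.

Sampling multiplies the weight of an interval by at most $K$, and splitting divides it by at least $K$. The new family has at most $(2B_iL/K)\cdot5LK=B_{i+1}$ intervals. So the invariants persist.

Each step takes $O(1)$ rounds, and one last round measures the remaining live weights $\ell(v)$. Part (1) of the lemma follows from (a), because $q\xi\le K^{-5}$.

### B.2 Small Sets Are Exposed

Fix an $s$-small set $M$, and note that $|M|\le s$. At all times $h\le K^qw$. So by (3), the $h$-weight leaving $M$ is always at most $\gamma s\delta$.

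For an interval $J$, let $\psi_i(J)=\min\{1,\,K^i|J\cap M|/t\}$. After $i$ steps, define
$$\Phi_i=\sum_{v\in M}\ \sum_{u:\ \{u,v\}\text{ live}}h(u,v)\,\psi_i(I_v(u)).$$
The intervals of $\mathcal I_v$ are disjoint and have weight at most $\tau d(v)$. Hence
$$\Phi_0\le\sum_{v\in M}\tau d(v)|M|/t\le\gamma s\delta .$$

**Claim B.1.** $\Phi_{i+1}\le\Phi_i+3\gamma s\delta$.

*Proof.* First consider sampling, with the intervals and $\psi_i$ held fixed. Let $\Psi$ be the sum of the same terms as in $\Phi_i$, taken over $u\in M$ and arbitrary $v$. The two sums differ only on pairs leaving $M$. So they differ by at most $\gamma s\delta$, both before and after sampling.

Let $J_a(u)$ be the level-$a$ interval containing $u$. If $v\in T_{u,a}$, then $I_v(u)=J_a(u)$. Therefore
$$\Psi=\sum_{u\in M}\sum_a\psi_i(J_a(u))\cdot(\text{live weight from }u\text{ into }T_{u,a}).$$
By (a), sampling increases $\Psi$ by at most $L\xi\,\mathrm{vol}(M)\le\gamma s\delta$. It thus increases the potential by at most $3\gamma s\delta$.

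Now consider splitting an interval $J\in\mathcal I_v$ of live weight $W$. Its non-singleton pieces $J'$ have live weights $W'\le W/K$ that sum to at most $W$. Hence
$$\sum_{J'}W'\psi_{i+1}(J')\le\min\Big\{W,\ \frac WK\cdot\frac{K^{i+1}|J\cap M|}{t}\Big\}=W\psi_i(J).$$
So splitting, together with the change from $\psi_i$ to $\psi_{i+1}$, does not increase the potential. ∎

Since $K^q\ge t$, we have $\psi_q(J)=1$ whenever $J$ meets $M$. So twice the live weight inside $M$ is at most $\Phi_q\le(3q+1)\gamma s\delta$. The quantity in part (2) of the lemma equals twice the live weight inside $M$ plus the $h$-weight leaving $M$. It is therefore at most $(3q+2)\gamma s\delta\le26r\,\gamma s\delta$. This proves Lemma 2.1. ∎

## C Small-Set Decomposition

This section proves Lemma 2.2. We maintain a partition of $V$ into *active* clusters, *finished* clusters and a *core* $R$. Initially every singleton is active and $R=\emptyset$. A phase has the following steps.

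1. Let $F'$ consist of the pairs of $F$ that join different active clusters.
2. For each active cluster $C$, apply Lemma A.1 with parameter $K^{-2}$ to the vector $(w_{F'}(C,C'))_{C'}$. A subset sum costs $O(|C|)$ queries. This divides the active clusters into at most $5LK^2$ *groups of $C$*. Each group is a single cluster or receives weight at most $\mathrm{vol}(C)/K^2$ from $C$.
3. Apply Lemma 2.1 to $F'$, using the groups of $C$ as the test sets of each $v\in C$.
4. Form a graph $H$ on the active vertices and a root $\rho$. It contains the recovered pairs with weights $h$, and an edge $\{v,\rho\}$ of weight $\ell(v)+w_F(v,R)$ for each active $v$.
5. Contract the active clusters in $H$, and apply Lemma A.2 with $m_0(C)=\mathrm{vol}(C)/\Gamma$. Move the clusters in the root's part to $R$. Every other part becomes one cluster. It is finished if it consists of fewer than $K$ old clusters, and active otherwise.

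Each phase divides the number of active clusters by at least $K$. So none remain after $r+1$ phases, which take $O(r^2)$ rounds. The output consists of the finished clusters and $R$.

**The weight between parts.** Let $P$ be a cluster finished in some phase, and let $C\subseteq P$ be an old cluster. We bound the $F'$-weight from $C$ to the outside of $P$.

- Fewer than $K$ groups of $C$ meet $P$. Those that are single clusters lie inside $P$. The others receive at most $\mathrm{vol}(C)/K$ in total.
- On the groups disjoint from $P$, Lemma 2.1(1) lets us replace $w_{F'}$ by $h$. The total error is at most $5LK^2\mathrm{vol}(C)/K^5\le\mathrm{vol}(C)/K$.

All unrecovered $h$-weight at vertices of $P$, and all their $F$-weight to the old core, is on root edges. These edges leave $P$. So the $F$-weight from $P$ to the old core and to the other vertices active in this phase is at most $\mathrm{cut}_H(P)+2\mathrm{vol}(P)/K$.

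By Lemma A.2(1), these bounds sum to at most $3\mathrm{vol}(V)/\Gamma$ per phase. Every pair separated by the output is counted in the first phase that finishes one of its endpoints. The total is at most $3(r+1)\mathrm{vol}(V)/\Gamma$, which gives part (1).

**Rounding a small set.** Fix an $s$-small $M$, and recall that $\gamma=K^{-5}$. After $j$ phases, we maintain a union $M_j$ of active and finished clusters, with error $\Delta_j=\mathrm{vol}(M\triangle M_j)$. Initially $M_0=M$ and $\Delta_0=0$.

Let $A$ be the set of active vertices in the next phase. The set $M\cap A$ is $s$-small with respect to $F'$. Since $M\cap R\subseteq M\triangle M_j$ and $K\le\gamma s$,
$$w_F(M\cap A,R)\le K\delta+\mathrm{vol}(M\cap R)\le\gamma s\delta+\Delta_j .$$
Lemma 2.1(2) then gives $\mathrm{cut}_H(M\cap A)\le27r\gamma s\delta+\Delta_j$. Every active $v$ has degree at most $3d(v)$ in $H$, so
$$\mathrm{cut}_H(M_j\cap A)\le27r\gamma s\delta+4\Delta_j .$$
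Round $M_j\cap A$ by Lemma A.2(2), and leave the rest of $M_j$ unchanged. The result $M_{j+1}$ avoids the new core. Since $m\ge\mathrm{vol}/\Gamma$,
$$\Delta_{j+1}\le\Delta_j+\frac\Gamma\alpha\big(27r\gamma s\delta+4\Delta_j\big).$$
Hence $\Delta_{j+1}+\gamma s\delta\le\Gamma^2(\Delta_j+\gamma s\delta)$. After $r+1$ phases, the error is at most $\Gamma^{2r+2}\gamma s\delta\le K^4\gamma s\delta=s\delta/K$. This gives part (2). ∎

## D Clustering

This section proves Lemma 2.3. Fix a set $S$ with $\mathrm{cut}(S)\le K\delta$. It is used only in the analysis.

**Refinement.** Start with $\mathcal P=\{V\}$ and $s=n^8$. We maintain that some union $\tilde S$ of parts has $\mathrm{vol}(S\triangle\tilde S)\le s\delta$. Initially this holds with $\tilde S=\emptyset$, because the graph is bounded.

Let $F$ be the set of pairs inside parts of $\mathcal P$. Such a pair crosses $M=S\triangle\tilde S$ exactly when it crosses $S$, so $M$ is $s$-small. While $s\ge K^6$, apply Lemma 2.2, replace $\mathcal P$ by its common refinement with the output, divide $s$ by $K$, and update $F$. The set $\tilde S\triangle M'$ shows that the invariant persists.

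There are at most $8r$ iterations, taking $O(r^3)$ rounds in total. At the end $|M|\le K^6$. Let $o(v)$ be the weight of the edges at $v$ that leave its part. By Lemma 2.2(1), $o(V)=O(r^2)\,\mathrm{vol}(V)/\Gamma$.

**Cleanup.** Apply Lemma A.1 with parameter $\tau$ to the $F$-weights at every vertex, and recover the pairs given by singleton intervals. Every unrecovered $F$-edge at $v$ has weight at most $\tau d(v)$. Let $\ell(v)$ be the total weight of these edges.

Let $H$ consist of the recovered $F$-edges with their true weights, together with root edges of weight
$$p(v)=\max\{0,\ \ell(v)-d(v)/K\}.$$
The unrecovered weight from $v$ into $M$ is at most $K^6\tau d(v)\le d(v)/K$. So each $v\in M$ has unrecovered weight at least $p(v)$ leaving $M$. It follows that
$$\mathrm{cut}_H(M)\le\mathrm{cut}_F(M)\le\mathrm{cut}(S).$$

Apply Lemma A.2 to $H$ with $m_0(v)=o(v)+d(v)/\Gamma$, and let $R$ be the set of vertices in the root's part. Output the common refinement of this partition and $\mathcal P$. Let $b(v)$ be the true weight of the edges at $v$ that leave its output part. Since $\ell(v)\le p(v)+d(v)/\Gamma$,
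$$b(v)\le m(v)\quad(v\notin R),\qquad b(v)\le m(v)+p(v)\quad(v\in R). \tag{4}$$

Every $F$-edge between output parts has an endpoint outside $R$. So the weight between output parts is at most $o(V)+m(V)=O(r^2)\,\mathrm{vol}(V)/\Gamma$. This proves part (1).

For part (2), round $M$ to $M'$ by Lemma A.2(2). Put $Z=M\triangle M'$ and $S'=\tilde S\triangle M'=S\triangle Z$. Then $S'$ is a union of output parts, and $m(Z)\le\mathrm{cut}(S)/\alpha$. This gives $\mathrm{vol}(Z)\le\Gamma\,\mathrm{cut}(S)/\alpha$.

An edge crossing $S'$ joins different output parts, and it either crosses $S$ or has an endpoint in $Z$. Also $Z\cap R\subseteq M$, so $p(Z\cap R)\le\mathrm{cut}_H(M)$. By (4),
$$\mathrm{cut}(S')\le\mathrm{cut}(S)+b(Z)\le(2+1/\alpha)\,\mathrm{cut}(S)\le10L\cdot\mathrm{cut}(S).$$
This proves part (2). ∎

## E Weight Reduction

This section proves Lemma 2.4. We call the vertices of the current contraction *nodes*, and allow edges of weight zero.

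**Claim E.1.** Given a node $x$ and a set of other nodes, in $r$ rounds and with $O(K^2)$ queries per round one can find either all edges from $x$ to the set, or $K$ such edges, each of weight at least $n^{-2}$ times that of every edge not found.

*Proof.* Place the set at the leaves of a tree of depth $r$ with at most $K$ children per internal vertex. Descend level by level. Measure the weight from $x$ to every child of the current subtrees, and keep the $K$ heaviest children.

When a subtree is discarded, the $K$ subtrees kept are at least as heavy as it. At each later level, the lightest weight kept drops by a factor of at most $K$. The total drop is at most $K^r\le n^2$. ∎

**Estimating $\lambda$.** We use a merging scheme in the style of [LPPP05]. In a phase, every node applies Claim E.1 to all other nodes. Start with singleton groups. While some group $C$ has fewer than $K$ nodes and is not the whole graph, merge it along the heaviest found edge leaving it. Then contract the groups. After $r$ phases one node remains.

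Consider one merge. A node of $C$ that did not find all its edges found $K$ of them, and one of these leaves $C$. So the merging edge has at least $n^{-2}$ times the weight of every edge leaving $C$. Its weight is therefore at least $\mathrm{cut}(C)/n^4$.

Let $\beta$ be the least weight of a merging edge. If $\beta=0$, the corresponding group is a cut of value zero. Otherwise, the first merge that joins the two sides of a minimum cut uses an edge crossing that cut, so $0<\beta\le\lambda$. Thus $U=n^4\beta$ satisfies $\lambda\le U\le n^4\lambda$.

**Contracting heavy edges.** Return to $G$ and declare every node active. In a phase, each active node applies Claim E.1 to the other active nodes. Call it *saturated* if it finds $K$ edges heavier than $U$. Contract all found edges heavier than $U$, which preserves every minimum cut. A new node is active if it contains a saturated node.

An unsaturated node finds all its edges to active nodes that are heavier than $n^2U$. So every edge of $G$ heavier than $n^2U$ always lies inside a node or joins two active nodes. Each phase divides the number of active nodes by at least $K$. When at most one is left, the total volume is at most $n^2\cdot n^2U\le n^8\lambda$.

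**Round complexity.** As described, each of the two procedures takes $O(r^2)$ rounds. To obtain $O(r)$, replace $K$ in phase $i\ge0$ by $K_i=K^{\lfloor(5/4)^i\rfloor}$, and use a search tree of depth $D_i=\lceil r/\lfloor(5/4)^i\rfloor\rceil$. The total drop in Claim E.1 is then at most $K_i^{D_i-1}\le K^r$, so the correctness arguments are unchanged.

Phase $i$ has at most $n/\prod_{j<i}K_j$ participating nodes, and each makes $O(K_i^2)$ queries per round. We have
$$2\lfloor(5/4)^i\rfloor-\sum_{j<i}\lfloor(5/4)^j\rfloor\le4+i-2(5/4)^i\le4,$$
so a round makes $O(K^4n)$ queries. There are $O(\log(2r))$ phases, and their depths sum to $O(r)$. ∎

## F 2-Respecting Cuts

This section proves Lemma 2.5. The reduction is that of [MN20, GMW21], and we use Lemma A.1 to find the relevant pairs of paths in one round.

Root the tree and label its vertices in depth-first order. For a tree edge $e$, the set $A_e$ of vertices below it is an interval. Query all the values $c(e)=\mathrm{cut}(A_e)$. The cut crossing exactly the tree edges $e$ and $e'$ has value
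$$c(e)+c(e')-2y(e,e'),$$
where $y(e,e')$ is the weight of the graph edges whose tree path contains both $e$ and $e'$. We need only consider pairs whose value is below both $c(e)$ and $c(e')$. Such a pair has $y(e,e')>\max\{c(e),c(e')\}/2$, and we call it *useful*.

**Finding the relevant pairs.** By the heavy-light decomposition, partition the tree edges into paths so that every root-to-vertex path uses edges of only $O(L)$ of them.

For each $e$, give every vertex the weight of its incident edges that cross $A_e$. This vector has sum $2c(e)$, and each of its subset sums costs $O(1)$ queries. Apply Lemma A.1 with parameter $1/4$. Let $e$ *mark* every path of the decomposition that has an edge above an endpoint of one of the resulting intervals. Then $e$ marks $O(L^2)$ paths.

If $(e,e')$ is useful, then $A_{e'}$ has weight more than $c(e)/2$ in this vector. So $A_{e'}$ is not contained in a single non-singleton interval, and it contains an endpoint. Thus $e$ marks the path of $e'$. By symmetry, $e'$ marks the path of $e$.

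**Forming matrices.** We create two kinds of matrices, whose entries are the cut values above.

- For distinct paths $P$ and $Q$, split each at its vertex closest to the other. For each resulting pair of segments, the rows are the edges in the segment of $P$ that mark $Q$. The columns are the edges in the segment of $Q$ that mark $P$.
- Within a single path, halve recursively, and form a matrix for every two sibling halves.

Every useful pair is an entry of some matrix, and the matrices have $O(nL^2)$ rows and columns in total.

The two segments of a matrix are edge-disjoint and lie on a common tree path. Number the rows and the columns outward from the gap between the segments. A graph edge then contributes to $y$ its weight times $\mathbf 1[i\le a]\,\mathbf 1[j\le b]$, for some $a$ and $b$. So each matrix $Y$ satisfies
$$Y_{ij}+Y_{i'j'}\le Y_{ij'}+Y_{i'j}\qquad(i<i',\ j<j').$$
In particular, the position of the leftmost minimum of a row is nondecreasing in the row index.

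**Searching the matrices.** As in [KK25], read up to $K$ evenly spaced rows of each matrix. Recurse on each block of rows between them, restricted to the columns between the adjacent leftmost minima. Each block has at most a $1/K$ fraction of the rows, so all row minima are found in $r+1$ rounds.

The blocks of one level share only boundary columns. So a matrix with $a$ rows and $b$ columns costs $O(K(a+b))$ queries per round, and all matrices together cost $O(KnL^2)$. The lightest cut among the row minima and the values $c(e)$ is the required cut. ∎
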